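\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\hb{\hfill$\Box$}

\title{Stability of simple closed geodesics on two-spheres\\ under the optimal pinching condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Put $\delta_*=(\frac1\pi\arccos\frac18)^2=0.2116\ldots$. We prove that every $\delta_*$-pinched Riemannian metric on $S^2$ has an elliptic simple closed geodesic, and that for every $\delta<\delta_*$ there is a $\delta$-pinched metric whose simple closed geodesics are all hyperbolic. This determines the exact range of pinching in which an assertion of Poincar\'e holds. It was previously known to hold for $\delta\ge\frac14$.}
\end{abstract}

{\bf Running title}: Stability of simple closed geodesics

\section{Introduction and main results}

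Let $g$ be a $C^\infty$ Riemannian metric on $S^2$ with Gauss curvature $K>0$. For $\delta\in(0,1]$, the metric is {\it $\delta$-pinched} if $\min K\ge\delta\max K$. After rescaling, this reads $\delta\le K\le1$.

A closed geodesic $c:\R/L\Z\to S^2$ is always parametrized by arc length, and $L=L(c)$ is its length. It is {\it simple} if it is injective. Its normal Jacobi fields are the solutions of
\begin{equation}\label{jac}
v''(t)+K(c(t))\,v(t)=0 .
\end{equation}
The eigenvalues of the monodromy matrix $X_c\in{\rm SL}(2,\R)$ of (\ref{jac}) are the {\it Floquet multipliers} of $c$. We call $c$ {\it elliptic} if they lie on the unit circle, the values $\pm1$ being allowed, and {\it hyperbolic} otherwise. It is {\it non-degenerate} if $1$ is not a multiplier.

For the existence of three simple closed geodesics on every Riemannian two-sphere, see \cite{LS}, \cite{Gra} and \cite{DMMS}.

The question of their stability goes back to \cite{Poi} of 1905, where Poincar\'e asserted that every convex surface has an elliptic simple closed geodesic. In \cite{Grj} of 1979, Grjuntal gave a counterexample. Under pinching conditions the assertion was recovered by Thorbergsson in \cite{Tho} of 1979, and by Ballmann, Thorbergsson and Ziller in \cite{BTZ} of 1982, whose hypothesis is $\delta\ge\frac14$. In \cite{CO} of 2004, Contreras and Oliveira showed that a $C^2$-dense set of metrics on $S^2$ has an elliptic closed geodesic, which need not be simple. In \cite{AM} of 2017, Abreu and Macarini obtained elliptic orbits from dynamical convexity. This route also stops at $\frac14$, since by Harris and Paternain \cite{HP} weaker pinching does not imply dynamical convexity. For recent work on Finsler metrics we refer to \cite{DD} and \cite{W2}. As far as we know, no pinching constant below $\frac14$ was known to force an elliptic closed geodesic, simple or not.

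We determine the optimal constant in Poincar\'e's assertion. Let
\begin{equation}\label{const}
\delta_*=\Big(\frac1\pi\arccos\frac18\Big)^2=0.2116\ldots
\end{equation}

\medskip
{\bf Theorem 1.1.} {\it Every $\delta_*$-pinched metric on $S^2$ has an elliptic simple closed geodesic.}

\medskip
{\bf Theorem 1.2.} {\it For every $\delta\in(0,\delta_*)$ there is a $\delta$-pinched $C^\infty$ metric on $S^2$ all of whose simple closed geodesics are hyperbolic.}

\medskip
Theorem 1.2 makes no claim about closed geodesics with self-intersections.

Our starting point is the argument of Wang \cite{W1} for closed characteristics on pinched convex hypersurfaces, which itself builds on \cite{BTZ}. Wang takes the lowest and the highest of a family of min-max orbits, estimates the indices of their second iterates by a comparison of Morse--Schoenberg type, and compares the result with Bott's iteration formula. His pinching makes both orbits elliptic. Below $\frac14$ neither of the two corresponding geodesics is forced to be elliptic, but the same argument shows that they can both be hyperbolic only if one is short and the other is long. We prove a sharp length inequality, Theorem 4.3, which excludes this when $\delta\ge\delta_*$. It can be viewed as a quantitative relative of Calabi's theorem that a sphere with $0\le K\le1$ and a simple closed geodesic of length $2\pi$ is round (see \cite{AH}). Equality holds on a sphere glued from four pieces of constant curvature, and we obtain Theorem 1.2 by changing the curvature of this sphere in thin strips. Comparison for convex geodesic polygons was applied to pinched spheres in \cite{ABHS}, and changes of curvature near a closed geodesic occur in \cite{Grj} and \cite{HP}.

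Throughout, $d$ is the Riemannian distance, and
\begin{equation}\label{kp}
k=\sqrt{\delta_*}=0.460\ldots,\qquad p=k\pi=1.445\ldots
\end{equation}
We shall use the values
\begin{equation}\label{values}
\cos p=\frac18,\qquad \sin p=\frac{\sqrt{63}}8,\qquad \cos\frac p2=\frac34,\qquad \sin^2\frac p4=\frac18,\qquad \cot\frac p4=\sqrt7 .
\end{equation}

\section{Critical point theory for simple closed geodesics}

This section recalls the existence theorem that we need.

Let $c$ be a closed geodesic of length $L$, and let $c^m$ be its $m$-th iterate. The second variation of length at $c^m$ is the quadratic form
\begin{equation}\label{form}
Q_m(v)=\int_0^{mL}\big(|v'|^2-K(c(t))|v|^2\big)\,dt,\qquad v\in W^{1,2}(\R/mL\Z).
\end{equation}
Its index and nullity are denoted by $i(c^m)$ and $\nu(c^m)$. The following is the non-degenerate case of the Lusternik--Schnirelmann theorem, cf. Theorem 1.3 of \cite{DMMS}.

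\medskip
{\bf Proposition 2.1.} {\it If all simple closed geodesics of a metric on $S^2$ are non-degenerate, then for each $j\in\{1,2,3\}$ there is a simple closed geodesic of index $j$.}

\medskip
Indeed, on $S^2$ the simple closed geodesics of length at most a given number form a compact set, which is finite if they are non-degenerate. The cited theorem then provides simple closed geodesics with non-trivial local homology in degrees $1$, $2$ and $3$. For a non-degenerate geodesic this degree is the index.

\section{Index theory for closed geodesics}

In this section we convert hyperbolicity into information about length, following \cite{BTZ} and Lemmas 4.1--4.2 of \cite{W1}.

For $|\omega|=1$, let $i_\omega(c)$ and $\nu_\omega(c)$ be the index and nullity of the Hermitian form $Q_1$ on complex functions with $v(t+L)=\omega v(t)$. By Bott \cite{Bot},
\begin{equation}\label{bott}
i(c^2)=i_1(c)+i_{-1}(c),\qquad \nu(c^2)=\nu_1(c)+\nu_{-1}(c).
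\end{equation}
Moreover $\nu_\omega(c)=\dim\ker(X_c-\omega)$, and $i_\omega(c)$ is constant on every arc of the unit circle that contains no Floquet multiplier. Hence
\begin{equation}\label{hyp}
i(c^2)=2i(c),\qquad \nu(c^2)=0\qquad\text{if $c$ is hyperbolic.}
\end{equation}

{\bf Lemma 3.1.} {\it Suppose $k^2\le K\le1$, and let $c$ be a closed geodesic. Then}
\begin{align}
L(c)\ge\pi/k\ &\Longrightarrow\ i(c^2)+\nu(c^2)\ge3,\label{ms1}\\
L(c)\le3\pi\ &\Longrightarrow\ i(c^2)\le5.\label{ms2}
\end{align}

{\bf Proof.} If $L\ge\pi/k$, then $Q_2\le0$ on the span of $1$, $\cos(\pi t/L)$ and $\sin(\pi t/L)$. If $L\le3\pi$ and $v$ is orthogonal to the five Fourier modes of frequency at most $2\pi/L$, then $\int v'^2\ge(3\pi/L)^2\int v^2\ge\int v^2$, and so $Q_2(v)\ge0$. \hb

\medskip
Together with (\ref{hyp}) this gives

\medskip
{\bf Lemma 3.2.} {\it Suppose $k^2\le K\le1$, and let $c$ be a hyperbolic closed geodesic. If $i(c)=1$, then $L(c)<\pi/k$. If $i(c)=3$, then $L(c)>3\pi$.} \hb

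\section{Comparison theorems for simple closed geodesics}

Here we show that the two geodesics of Lemma 3.2 cannot coexist if they are simple. Recall Klingenberg's theorem \cite{Kli}: if $0<K\le1$ on $S^2$, the injectivity radius is at least $\pi$. Thus geodesic segments of length at most $\pi$ are minimizing, and uniquely so if they are shorter than $\pi$.

\medskip
{\bf Lemma 4.1.} {\it Suppose $0<\kappa^2\le K\le1$, and let $c$ be a simple closed geodesic.

(i) A geodesic segment with end points on $c$ which is not contained in $c$ has length at least $\pi$.

(ii) A geodesic segment whose interior does not meet $c$ has length at most $\pi/\kappa$.

(iii) If $L(c)<4\pi$, every other simple closed geodesic meets $c$ in exactly two points.}

\medskip
{\bf Proof.} (i) Let $Y\subset c\times c$ be the compact set of pairs whose distance along $c$ is at least $\pi$. We claim that $d\ge\pi$ on $Y$. Where the distance along $c$ equals $\pi$, we have $d=\pi$. So if the claim fails, $d|_Y$ attains its minimum at an interior point of $Y$. The corresponding shortest segment is perpendicular to $c$ at both ends. Its variation by the parallel unit normal field keeps the end points on $c$ and has second variation $-\int K<0$, a contradiction. Now a segment of length less than $\pi$ with end points on $c$ joins a pair outside $Y$. By uniqueness it is a subarc of $c$.

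(ii) Let $r$ be the distance to $c$, and fix $\lambda\in(0,\kappa)$. The second variation formula gives $r\le\pi/(2\kappa)$. Apply it along a shortest segment from $c$ to a point $z\notin c$, with the normal field $\cos(\lambda t)/\cos(\lambda r(z))$. This yields an upper support function for $r$ at $z$ whose Hessian in the direction normal to the segment is at most $-\lambda\tan(\lambda r(z))$. Hence $h=\sin(\lambda r)$ satisfies $h''+\lambda^2h\le0$ in the support sense along any geodesic disjoint from $c$. By Sturm comparison, $h$ cannot stay positive on an interval longer than $\pi/\lambda$. Let $\lambda\to\kappa$.

(iii) Two distinct simple closed geodesics meet, by the Gauss--Bonnet theorem. They do so transversally, in an even number of points. By (i), applied to the other geodesic, these points cut $c$ into arcs of length at least $\pi$. \hb

\medskip
Next let $\Omega\subset S^2$ be a closed disc bounded by two geodesic segments from $P$ to $P'$, with interior angles $\vartheta,\vartheta'\in(0,\pi)$ at $P,P'$. Call one segment the {\it base}, and let $s/k$ be its length. On the other segment take points $a,b$, in the order $P,a,b,P'$, such that the subarcs $Pa$ and $bP'$ have lengths $e/k$ and $e'/k$. Assume $s\in(0,\pi)$ and $e,e'\in[0,\pi)$. On the unit sphere put
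\begin{align*}
\bar P&=(1,0,0),\qquad \bar P'=(\cos s,\sin s,0),\qquad
\bar a=(\cos e,\ \sin e\cos\vartheta,\ \sin e\sin\vartheta),\\
\bar b&=\cos e'\,\bar P'+\sin e'\,(\cos\vartheta'\sin s,\ -\cos\vartheta'\cos s,\ \sin\vartheta').
\end{align*}
The broken geodesic $\bar a\bar P\bar P'\bar b$ has sides $e,s,e'$ and angles $\vartheta,\vartheta'$. We have
\begin{equation}\label{inner}
\bar a\cdot\bar b=U\cos s+V\sin s+Z,
\end{equation}
where
\begin{equation}\label{UVZ}
\begin{aligned}
U&=\cos e\cos e'-\sin e\sin e'\cos\vartheta\cos\vartheta',\\
V&=\sin e\cos e'\cos\vartheta+\cos e\sin e'\cos\vartheta',\\
Z&=\sin e\sin e'\sin\vartheta\sin\vartheta'.
\end{aligned}
\end{equation}

We use Cauchy's arm lemma (see \cite{AZ}). Suppose two convex spherical polygons $z_0\ldots z_N$ and $z'_0\ldots z'_N$ have equal corresponding sides, except possibly $z_Nz_0$ and $z'_Nz'_0$. If the angles of the first at $z_1,\ldots,z_{N-1}$ do not exceed those of the second, then $|z_0z_N|\le|z'_0z'_N|$. The next lemma is an instance of Alexandrov's method of comparison polygons.

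\medskip
{\bf Lemma 4.2.} {\it Suppose $K\ge k^2$, the perimeter of $\Omega$ is less than $2\pi/k$, and the spherical polygon $\bar a\bar P\bar P'\bar b$ is convex. Then $\cos(k\,d(a,b))\ge\bar a\cdot\bar b$.}

\medskip
{\bf Proof.} Multiply all lengths by $k$. Since $\partial\Omega$ is convex, $\Omega$ with its length metric $d_\Omega\ge d$ is an Alexandrov space of curvature at least $1$, and its shortest paths are geodesics of $g$.

Subdivide the broken geodesic $aPP'b$ by points $a=z_0,\ldots,z_N=b$, including $P$ and $P'$. Choose them so that each piece is minimizing and each triple $(a,z_j,z_{j+1})$ has perimeter less than $2\pi$. This is possible because $d_\Omega(a,z_j)$ is at most half the perimeter of $\Omega$. Join $a$ to each $z_j$ by a shortest path in $\Omega$. These paths do not cross, so the angles between consecutive ones at $a$ add up to at most $\pi$. The path to $z_j$ divides the interior angle of $\Omega$ at $z_j$ into two parts.

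Replace each triangle $az_jz_{j+1}$ by the spherical triangle with the same sides, which may be degenerate. By Toponogov's theorem \cite{BBI} no angle increases. Laid side by side around their common vertex, the spherical triangles therefore form a convex polygon. Its sides $z_jz_{j+1}$ equal those of the correspondingly subdivided polygon $\bar a\bar P\bar P'\bar b$, its angles at $z_1,\ldots,z_{N-1}$ are not larger, and its last side is $d_\Omega(a,b)$. By the arm lemma, $d_\Omega(a,b)$ is at most the spherical distance from $\bar a$ to $\bar b$. \hb

\medskip
{\bf Theorem 4.3.} {\it Suppose $k^2\le K\le1$. If there is a simple closed geodesic $c$ with $L(c)\le\pi/k$, then every simple closed geodesic $\gamma$ satisfies $L(\gamma)\le3\pi$.}

\medskip
{\bf Proof.} Assume $L(\gamma)>3\pi$. Since $\pi/k<3\pi$, Lemma 4.1 shows that $\gamma$ meets $c$ in exactly two points $P,P'$. They cut $c$ into arcs of lengths $s_1/k,\,s_2/k$, and $\gamma$ into arcs of lengths $\tau_+\ge\tau_-$. By Lemma 4.1 again,
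\begin{equation}\label{arcs}
s_1,s_2\ge p,\qquad s_1+s_2\le\pi,\qquad \pi\le\tau_\pm\le\pi/k .
\end{equation}
In particular $|\cos s_j|\le\frac18$ and $\sin s_j\ge\frac{\sqrt{63}}8$. Put $E_\pm=k(\tau_\pm-\pi)/2$. Then
\begin{equation}\label{E}
0\le E_-\le E_+\le\frac{\pi-p}2<1,\qquad E_++E_->\frac p2 .
\end{equation}

The two geodesics divide $S^2$ into four discs $\Omega_{\pm,j}$. Here $\Omega_{\pm,j}$ has the $j$-th arc of $c$ as base and the arc of length $\tau_\pm$ as its other side. Each has perimeter at most $(2\pi-p)/k$. If $\theta,\theta'$ are the angles of $\Omega_{+,1}$ at $P,P'$, then $\Omega_{-,2}$ has the same angles, while $\Omega_{+,2}$ and $\Omega_{-,1}$ have the angles $\pi-\theta,\pi-\theta'$.

In $\Omega_{\pm,j}$ choose $a,b$ with $e+e'=2E_\pm$. The arc of $\gamma$ from $a$ to $b$ then has length $\pi$, so $d(a,b)=\pi$. Lemma 4.2 gives
\begin{equation}\label{basic}
U\cos s_j+V\sin s_j+Z\le\cos p=\frac18
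\end{equation}
whenever the model polygon is convex.

\medskip
{\bf Claim 1.} {\it We have $|\cos\theta|\le\frac13$ and $|\cos\theta'|\le\frac13$.}

\medskip
Take $e=2E_+$ and $e'=0$ in the disc $\Omega_{+,j}$ whose angle at $P$ is at most $\pi/2$. The model is a triangle, hence convex, and (\ref{basic}) reads
$$\cos e\cos s_j+|\cos\theta|\sin e\sin s_j\le\frac18 .$$
By (\ref{E}) we have $p/2\le e\le\pi-p$. Therefore
$$|\cos\theta|\le\frac{1+|\cos e|}{\sqrt{63}\,\sin e}\le\frac{\cot(p/4)}{\sqrt{63}}=\frac13 .$$
The same argument applies to $\theta'$.

\medskip
Write $s_1=\frac\pi2-w-y$ and $s_2=\frac\pi2-w+y$. By (\ref{arcs}), $w\ge0$ and $w+|y|\le\frac\pi2-p$. Hence
$$\cos w\cos y\ge\sin p>0.99,\qquad |\tan y|\le1/\sqrt{63}.$$
From now on $U,V,Z$ denote the expressions (\ref{UVZ}) with $(\vartheta,\vartheta')=(\theta,\theta')$.

\medskip
{\bf Claim 2.} {\it If $e+e'=2E_\pm$ and $0<e,e'\le1$, then $U>0$ and}
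\begin{equation}\label{main}
0.99\,|U\tan y\pm V|+Z\le\frac18 .
\end{equation}

First we check that the model polygons are convex. The points $\bar a,\bar b$ lie on the same side of the base. The inner unit normal of the side $\bar P\bar a$ is $(0,\sin\vartheta,-\cos\vartheta)$. By Claim 1, its inner product with $\bar b$ is
$$\sin\vartheta\,(\cos e'\sin s_j-\sin e'\cos\vartheta'\cos s_j)-\cos\vartheta\sin\vartheta'\sin e'\ \ge\ 0.9\cos e'-\tfrac38\sin e'>0 .$$
Symmetrically, $\bar a$ lies on the inner side of $\bar P'\bar b$. So (\ref{basic}) applies.

Passing to the supplementary angles changes the sign of $V$ and leaves $U$ and $Z$ unchanged. Thus the inequalities (\ref{basic}) for $\Omega_{\pm,1}$ and $\Omega_{\pm,2}$ together say that
$$\sin w\,(U\cos y\mp V\sin y)+\cos w\,|U\sin y\pm V\cos y|+Z\le\frac18 .$$
Since $U\ge\cos^21-\frac19>0.18$ and $|V|\le\frac13$, the first term is non-negative. This proves Claim 2.

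\medskip
Take $e=e'=E_+$ in (\ref{main}). As $\sin\theta\sin\theta'\ge\frac89$, we get $\sin^2E_+\le\frac9{64}$, and so $E_+<0.385$. With (\ref{E}) it follows that
\begin{equation}\label{range}
\frac13<E_\pm<0.385,\qquad \sin^2E_\pm\le\frac9{64},\qquad \sin2E_\pm>0.6 .
\end{equation}
Put $m=\frac12(\cos\theta+\cos\theta')$ and $n=\frac12(\cos\theta-\cos\theta')$, so that $|m|,|n|\le\frac13$. For $e=E_\pm+x$ and $e'=E_\pm-x$, the function $U$ is even in $x$, and
$$V=m\sin2E_\pm+n\sin2x,\qquad Z=(\sin^2E_\pm-\sin^2x)\sin\theta\sin\theta'.$$
We use the two values of $x$ with $|x|=\arcsin(|n|/2)<0.17$. By (\ref{range}), Claim 2 applies to both. Let $U_\pm>0$ be the common value of $U$. For one of the two values of $x$,
$$|U\tan y\pm V|=|U_\pm\tan y\pm m\sin2E_\pm|+n^2\cos x ,$$
and $\cos x>0.98$. Moreover $\sin\theta\sin\theta'\ge1-2m^2-2n^2$, whence
$$Z\ge\sin^2E_\pm-\tfrac9{32}(m^2+n^2)-\tfrac14n^2 .$$
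Because $0.99\cdot0.98>\frac9{32}+\frac14$, the inequality (\ref{main}) yields
\begin{equation}\label{last}
\sin^2E_\pm+0.99\,|U_\pm\tan y\pm m\sin2E_\pm|\le\frac18+\frac9{32}m^2 .
\end{equation}
For one choice of the sign $\pm$, the two terms inside the absolute value do not have opposite signs, and the absolute value is then at least $0.6|m|$. Adding the two inequalities (\ref{last}), we obtain
$$\sin^2E_++\sin^2E_-\le\frac14+\frac9{16}m^2-0.59|m|\le\frac14=2\sin^2\frac p4 .$$
The function $\sin^2$ is convex and increasing on $[0,\pi/4]$. Hence $E_++E_-\le p/2$, which contradicts (\ref{E}). \hb

\section{Proofs of the main theorems}

We first construct a sphere on which equality holds in Theorem 4.3. Define $\alpha,\beta\in(0,\pi/2)$ by
\begin{equation}\label{ab}
\cos\alpha=\frac13,\qquad \sin\beta=\frac{\sqrt2}3 .
\end{equation}
In the round sphere of curvature $k^2$, let $R$ be the convex quadrilateral whose vertices have longitude $\pm\beta$ and latitude $\pm p/2$. Its two {\it long sides} lie on meridians and have length $\pi$. By (\ref{values}),
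$$\cos\frac p2\,\sin\beta=\sin\frac p4,\qquad \tan\frac p2=\cos\beta,\qquad \cos\frac\pi4\,\sin\beta=\cos\alpha .$$
By the formulae for right spherical triangles, these identities say in turn that the two {\it short sides} of $R$ have length $\pi/2$, that the {\it midline} of longitude $0$ has length $\pi/(2k)$, and that all angles of $R$ equal $\pi-\alpha$. The midline is perpendicular to the short sides.

Glue two copies of $R$ along corresponding short sides. This gives an annulus $A$ of curvature $k^2$. Each boundary component consists of two segments of length $\pi$, which meet at angles $2\pi-2\alpha$. Fill it with the lune of the unit sphere between the longitudes $\pm\alpha$. The result is a sphere $M_0$ with total angle $2\pi$ at every point. Its curvature $K_0$ equals $k^2$ on $A$ and $1$ on the two lunes. Its geodesics are made of great circle arcs and are determined by their initial directions.

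The sphere $M_0$ has three reflections, whose fixed sets are simple closed geodesics:
\begin{itemize}
\item $c_1$ consists of the two midlines, and $L(c_1)=\pi/k$;
\item $c_2$ consists of the arcs of latitude $0$ in the four pieces;
\item $c_3$ consists of the two short sides and the middle meridians of the two lunes, and $L(c_3)=3\pi$.
\end{itemize}

{\bf Lemma 5.1.} {\it (i) The monodromy matrix of $v''+K_0(c_2(t))v=0$ is hyperbolic.

(ii) Let $\gamma$ be a closed geodesic of $M_0$ which is transverse to $c_1$ and $c_3$, crosses $c_1$ twice per period, and crosses $c_3$ at most twice per period. Then $\gamma$ is $c_2$.}

\medskip
{\bf Proof.} (i) Half of $c_2$ consists of an arc of length $2\alpha$ with $K_0=1$ and an arc of length $2\beta/k$ with $K_0=k^2$. Its transfer matrix has trace
$$2\cos2\alpha\cos2\beta-\Big(k+\frac1k\Big)\sin2\alpha\sin2\beta=-\frac{70+16\sqrt7\,(k+1/k)}{81}<-2 .$$
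The monodromy matrix is its square.

(ii) The crossings with $c_1$ divide $\gamma$ into two half-open arcs. An arc which stays in $A$ develops to half a great circle of length $\pi/k$. It goes once around $A$ and crosses both short sides. An arc which enters an open lune passes through it either from vertex to vertex, meeting $c_3$ twice, or from the interior of one side to the interior of the other, meeting $c_3$ once. As there are at most two crossings with $c_3$, each arc makes exactly one passage of the last kind, and $\gamma$ avoids the short sides. So $\gamma$ runs in turn through a copy of $R$, a lune, the other copy of $R$ and the other lune, each time from one long side to the other.

In each piece let the longitude $\varphi$ increase along $\gamma$, and let the latitude be positive on a fixed side of $c_2$. Write $f(\varphi)$ for the tangent of the latitude of $\gamma$. Since $\gamma$ is a great circle arc in each piece, $f''+f=0$. Suppose $\gamma$ crosses a long side at signed distance $z\in(-\frac\pi2,\frac\pi2)$ from its midpoint, making an angle $\chi$ with its normal. There
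\begin{equation}\label{jump}
(f,f')=\frac{(\sin z,\tan\chi)}{\cos z}\ \text{ in the lune},\qquad
(f,f')=\frac{(\sin kz,\tan\chi)}{\cos kz}\ \text{ in }R .
\end{equation}
The quantity $1+f^2+f'^2$ is constant in each piece. By (\ref{jump}) it is multiplied by $W(z)=\cos^2kz/\cos^2z$ when $\gamma$ leaves a copy of $R$, and divided by $W(z)$ when $\gamma$ enters one. Let $z_j^{\rm in},z_j^{\rm out}$ be the values of $z$ at which $\gamma$ enters and leaves the $j$-th copy. Since $\gamma$ is closed,
\begin{equation}\label{closed}
W(z_1^{\rm in})W(z_2^{\rm in})=W(z_1^{\rm out})W(z_2^{\rm out}).
\end{equation}
The function $W$ is strictly increasing in $|z|$. Moreover $f(\pm\beta)=f(0)\cos\beta\pm f'(0)\sin\beta$, so $|z_j^{\rm out}|-|z_j^{\rm in}|$ has the sign of $ff'$ on the $j$-th midline.

Assume $\gamma$ is not $c_2$, so that $(f,f')$ never vanishes. By (\ref{ab}) and (\ref{jump}), the value of $(f,f')$ on the middle meridian of a lune is a positive multiple of $T(\mu)$ applied to its value on the preceding midline, where
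$$T(\mu)=\begin{pmatrix}\sqrt7\mu-4&\sqrt2\mu+2\sqrt{14}\\ -(2\sqrt{14}\mu+\sqrt2)&-(4\mu-\sqrt7)\end{pmatrix},\qquad \mu=\frac{\sin z}{\sin kz}.$$
Here $\mu=1/k$ for $z=0$. The ratio $\mu$ decreases with $|z|$, so $\mu>1/\sin(p/2)=4/\sqrt7$. Hence the first row of $T(\mu)$ is positive, the second is negative, and $\det T(\mu)=81\mu>0$.

By reversing $\gamma$, we see that the passage from the middle meridian to the next midline is a positive multiple of $ST(\mu')^{-1}S$. Here $S={\rm diag}(1,-1)$ and again $\mu'>4/\sqrt7$. This matrix has a negative first column and a positive second column. Consequently all entries of $ST(\mu')^{-1}S\,T(\mu)$ are negative. Thus $ff'\ge0$ on one midline implies $ff'>0$ on the next. It follows that $ff'$ is positive on both midlines or negative on both. Either case contradicts (\ref{closed}). \hb

\medskip
We can now prove the two theorems.

\medskip
{\bf Proof of Theorem 1.1.} Rescale so that $k^2\le K\le1$, and suppose that all simple closed geodesics are hyperbolic. They are then non-degenerate, and Proposition 2.1 gives simple closed geodesics $c$ and $\gamma$ with $i(c)=1$ and $i(\gamma)=3$. By Lemma 3.2, $L(c)<\pi/k$ and $L(\gamma)>3\pi$. This contradicts Theorem 4.3. \hb

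\medskip
{\bf Proof of Theorem 1.2.} Fix $\delta<k^2$. Choose $\eta\in(0,k^2/10)$ so small that $k^2-2\eta\ge\delta(1+2\eta)$ and that the Mathieu equations
\begin{equation}\label{mathieu}
v''+(k^2+\eta\cos2kt)\,v=0,\qquad v''+(1+\eta\cos2t)\,v=0
\end{equation}
have hyperbolic monodromy over the periods $\pi/k$ and $\pi$ respectively. This holds for all small $\eta>0$, since both equations lie in the first zone of instability \cite{MW}.

{\it The metrics.} The sphere $M_0$ is a surface of bounded curvature in the sense of Alexandrov. Its curvature measure is $K_0\,dA$, with no contribution from the edges or vertices. By Reshetnyak's theorem \cite{Res}, $M_0$ is isometric to $(S^2,e^{2u}g_{\rm can})$, where $g_{\rm can}$ is the unit round metric and
$$1-\Delta u=K_0e^{2u}.$$
The curvature measure has no atoms, so $e^{2u}\in L^q$, and hence $u\in W^{2,q}$, for all $q<\infty$. The reflections in $c_1$ and $c_3$ generate a finite group $G$ of conformal and anticonformal maps. After a M\"obius transformation we may assume $G\subset{\rm O}(3)$. Then $u$ is $G$-invariant.

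Let $t$ be arc length on $c_1$ and on $c_3$, measured from a common point. For large $j\in\Z$ choose smooth $G$-invariant functions $F_j$ and $\psi_j$ as follows.
\begin{itemize}
\item $k^2\le F_j\le1$, $F_j=1$ on $c_3$, and $F_j=K_0$ outside the $\frac1j$-neighbourhood of the long and short sides.
\item $|\psi_j|\le1$, and $\psi_j=0$ outside the $\frac1j$-neighbourhood of $c_1\cup c_3$. Moreover $\psi_j\to\cos2kt$ in $L^1(c_1)$ and $\psi_j\to\cos2t$ in $L^1(c_3)$.
\end{itemize}
The last requirement is compatible with $G$, which acts on both curves by $t\mapsto\pm t$.

Put $K_j=F_j+\eta\psi_j$. Then $K_j\to K_0$ boundedly and almost everywhere. Choose smooth positive $G$-invariant functions $\rho_j$ converging uniformly to $e^{2u}$, normalized by $\int K_j\rho_j\,dA_{\rm can}=4\pi$. Let $u_j$ solve
$$1-\Delta u_j=K_j\rho_j,$$
with the same mean value as $u$. Then $u_j$ is smooth and $G$-invariant, and $u_j\to u$ in every $W^{2,q}$, hence in $C^1$. The curvature of $g_j=e^{2u_j}g_{\rm can}$ is
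\begin{equation}\label{Kj}
K_j\rho_je^{-2u_j}=(1+o(1))K_j ,
\end{equation}
with $o(1)$ uniform. For large $j$ it lies in $[k^2-2\eta,1+2\eta]$, so $g_j$ is $\delta$-pinched.

As fixed sets of reflections, $c_1$ and $c_3$ are geodesics of $g_j$. Their lengths tend to $\pi/k$ and $3\pi$, and the coefficients of their Jacobi equations converge in $L^1$ to those of (\ref{mathieu}). Hence both are hyperbolic for large $j$.

\medskip
{\bf Claim.} {\it For large $j$, every simple closed geodesic of $g_j$ is hyperbolic.}

\medskip
Otherwise, along a subsequence, $g_j$ has an elliptic simple closed geodesic $\gamma_j$, which is different from $c_1$ and $c_3$. Apply Lemma 4.1 after rescaling; note that $3\pi\sqrt{1+2\eta}<4\pi$. It shows that $\gamma_j$ crosses each of $c_1$ and $c_3$ exactly twice, and that the lengths of the $\gamma_j$ are bounded. The Christoffel symbols of $g_j$ converge uniformly, so a subsequence of the $\gamma_j$ converges in $C^1$ to a closed curve $\gamma$. Subarcs of $\gamma_j$ of length at most $\pi/\sqrt{1+2\eta}$ are minimizing, so $\gamma$ is a closed geodesic of $M_0$.

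Transverse crossings persist under $C^1$-convergence. Hence $\gamma$ has at most two transverse crossings per period with each of $c_1$ and $c_3$. It also meets $c_1$, since every $\gamma_j$ does. If $\gamma$ is tangent to $c_1$ or $c_3$, it is an iterate of that curve, and the crossings with the other curve show that it is the first iterate. Otherwise Lemma 5.1 (ii) applies. So $\gamma$ is $c_1$, $c_2$ or $c_3$, traversed once.

{\it Case $\gamma=c_2$.} This curve meets the long sides, $c_1$ and $c_3$ in finitely many points. By (\ref{Kj}), the curvature of $g_j$ along $\gamma_j$ converges in $L^1$ to $K_0\circ c_2$. By Lemma 5.1 (i), $\gamma_j$ is hyperbolic for large $j$, a contradiction.

{\it Cases $\gamma=c_1$ and $\gamma=c_3$.} In Fermi coordinates about $\gamma$, write $g_j=dr^2+h^2d\sigma^2$. Then $h_r=-\int_0^rK_{g_j}h\,dr$, and along $\gamma_j$ we have $r''=hh_r\sigma'^2$. Thus the signed distance $r$ is a non-zero periodic solution of
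$$r''+q_jr=0 .$$
Up to a factor $1+o(1)$, the value of $q_j$ is a weighted mean of $K_j$ over the normal segment from $\gamma$ to the point of $\gamma_j$. In particular $k^2-2\eta\le q_j\le1+2\eta$ for large $j$.

If $\gamma=c_3$, let $\phi$ be the argument of $r'+\sqrt{-1}\,r$, so that $\phi'=\cos^2\phi+q_j\sin^2\phi$. Near the two meridians of the lunes we have $q_j\ge1-2\eta$, on a set of parameters of measure $2\pi-o(1)$. Up to an error $o(1)$, the increase of $\phi$ over one period therefore lies between
$$2\pi(1-2\eta)+\pi(k^2-2\eta)>2\pi\qquad\text{and}\qquad 3\pi(1+2\eta)<4\pi .$$

If $\gamma=c_1$, let $\phi$ be the argument of $r'+\sqrt{-1}\,kr$, so that $\phi'=k\cos^2\phi+(q_j/k)\sin^2\phi>0$. Outside a set of measure $o(1)$ we have $q_j\le k^2+2\eta$. The increase of $\phi$ over one period is therefore positive and at most $\pi(1+2\eta/k^2)+o(1)<2\pi$.

For a periodic solution the increase must be a multiple of $2\pi$, so both cases are impossible. This proves the Claim, and $g_j$ is the required metric for large $j$. \hb

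\end{document}
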